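\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{notation}[theorem]{Notation}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\osc}{osc}

\title{Path-dependent Martingale Problems with Bounded Drift:\\ When Is There a Driving Noise?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

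{\bf Abstract.}
The martingale problem for the scalar equation $dX_t=\beta(t,X)dt+dW_t$ is well-posed for every bounded path-dependent drift $\beta$. We ask whether its solution can be built from some Brownian motion, possibly different from $W$. The answer depends on the H\"older exponent of $\beta$ for the uniform norm, and the critical value is $\frac13$. Above $\frac13$, the filtration of $X$ is always generated by a Brownian motion, although the equation may have no strong solution. In the other direction, we construct an arbitrarily small drift, H\"older continuous of every order below $\frac13$, for which no solution exists in any filtration generated by a process with independent increments. In particular, the non-Brownian filtrations discovered by Dubins, Feldman, Smorodinsky and Tsirelson already occur with a bounded continuous drift.

\bigskip
{\bf MSC 2020} Classification. 60H10; 60J65; 60G44; 60G07.

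\section{Introduction}

Barrasso and Russo \cite{BR1} showed that a well-posed path-dependent martingale problem gives a \textit{path-dependent canonical class} $(\P^{s,\eta})$, indexed by starting times and starting paths. Their calculus, and the theory of backward equations which rests on it \cite{BR2}, take place in the filtration of the solution and do not assume that this filtration comes from a driving noise. The present paper studies when such a noise exists. We consider their simplest non-degenerate example,
\begin{equation}\label{SDE}
X_t=\eta(t)\ \text{ for }t\le s,\qquad X_t=\eta(s)+\int_s^t\beta(u,X)du+W_t-W_s\ \text{ for }t\ge s,
\end{equation}
where $X$ is real-valued and $\beta$ is a bounded non-anticipative functional. By Girsanov's theorem, \eqref{SDE} has a weak solution, whose law $\P^{s,\eta}$ is unique.

If $\beta(t,X)$ depends only on $(t,X_t)$, then $X$ is adapted to $W$, by a theorem of Zvonkin \cite{Zv}. Tsirelson \cite{Ts75} found a bounded path-dependent drift for which this fails. This led to the question whether another Brownian motion generates the filtration, see \cite{SY}. For Tsirelson's drift the answer is positive, as \'Emery and Schachermayer proved in \cite{ES1}; other particular filtrations are treated in \cite{Em}. On the other hand, Dubins, Feldman, Smorodinsky and Tsirelson \cite{DFST} used Vershik's theory \cite{Ve} to build a law, equivalent to Wiener measure, whose filtration is not Brownian. Its density can be taken close to $1$, see \cite{FT} and the expositions \cite{Sch,BSE,Ts98}. Those constructions give a drift which is square integrable in time, with no uniform bound. To our knowledge it has not been decided whether a bounded drift can have the same effect. Nor do we know of a regularity condition which ensures a Brownian filtration in a range where strong solutions may fail to exist. The coupling method of \cite{KS}, which covers H\"older path-dependent coefficients, concerns the law of the solution and not its filtration.

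We address both questions. The H\"older exponent $\gamma$ below refers to the uniform norm on paths.
\begin{itemize}
\item If $\gamma>\frac13$, then under every $\P^{s,\eta}$ the filtration of $X$ is generated by a Brownian motion. In fact $\int H\,dW$ generates it for a generic predictable $H$ with values $\pm1$. No regularity in time is needed (Theorem \ref{ThPos}).
\item There is an arbitrarily small continuous drift, $\gamma$-H\"older for every $\gamma<\frac13$, such that \eqref{SDE} has no solution in any filtration generated by independent increments, whichever Brownian motion of that filtration is taken as $W$. The density of $\P^{0,0}$ with respect to Wiener measure can at the same time be uniformly close to $1$ (Theorem \ref{ThNeg}).
\end{itemize}
Strong solutions may fail to exist for every $\gamma<1$, see Example \ref{ExTs}. We do not settle the endpoint $\gamma=\frac13$, and the positive result is proved in dimension one only.

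The exponent has the following origin. Suppose that two drifts differ by $\varepsilon$. A non-anticipative coupling can keep the two paths together except during some excursions. The largest one typically has height $\varepsilon$ and duration $\varepsilon^2$, so it has $\varepsilon^{-2}$ possible locations. A functional which is to notice it must read $\varepsilon^{-2}$ increments of size $\varepsilon$, and reading all of them without ambiguity takes a precision $\varepsilon^3$. The drift can therefore react by $\varepsilon^{3\gamma}$, which is smaller than $\varepsilon$ exactly when $\gamma>\frac13$.

Several ingredients are borrowed. Iterated Kantorovich distances and the counting of tree automorphisms come from \cite{Ve} and are also central in \cite{DFST}. Testing a filtration on two copies of itself is the cosiness argument of \cite{Ts97,ES2}. Correcting a drift by reflected excursions is close to the sticky couplings of \cite{EZ}, and our use of the triangle inequality is in the spirit of path coupling \cite{BD}. That Lipschitz functions for a uniform norm have a small total influence was observed in \cite{Au}. The final category argument follows the approach of \cite{BuRo} to Ornstein's theorem. The main new estimates are Propositions \ref{PropLip} and \ref{PropA}.

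The plan is the following. Section \ref{SPrel} fixes the vocabulary, and Section \ref{SNeg} constructs the counterexample. In Section \ref{SFlip} we estimate how a H\"older functional of a random walk reacts when its excursions are reflected one at a time. Section \ref{SWalk} deduces a stability bound for random walks with a path-dependent bias, and Section \ref{SPos} converts that bound into a generating Brownian motion. Two technical lemmas are proved in the Appendix.

\section{Preliminaries}\label{SPrel}

We write $\Omega:=\mathcal{C}(\R_+,\R)$ and $\|\omega\|_t:=\sup_{u\le t}|\omega(u)|$. The norm of $\mathcal{L}^p$ is denoted $\|\cdot\|_{\mathcal{L}^p}$, and $\osc_J\omega$ is the oscillation of $\omega$ on an interval $J$. A \textbf{sign} is an element of $\{-1,1\}$. Constants $C$ may change from line to line. Filtrations in continuous time fulfill the usual conditions.

\begin{definition}
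A \textbf{drift} is a bounded Borel map $\beta:\R_+\times\Omega\to\R$ such that $\beta(t,\omega)$ depends only on $t$ and on the restriction of $\omega$ to $[0,t]$. A \textbf{solution} of \eqref{SDE} in a filtration $\mathbb{G}$ is a pair $(X,W)$ verifying \eqref{SDE}, with $X$ continuous and $\mathbb{G}$-adapted and $W$ a $\mathbb{G}$-Brownian motion. We denote by $(\F^{s,\eta}_t)_{t\ge s}$ the canonical filtration of $\Omega$, augmented under $\P^{s,\eta}$.
\end{definition}

\begin{hypothesis}[with exponent $\gamma\in{]0,1[}$]\label{HypH}
There exists $K\ge1$ such that, for all $t,\omega,\omega'$,
\[
|\beta(t,\omega)|\le K,\qquad|\beta(t,\omega)-\beta(t,\omega')|\le K\|\omega-\omega'\|_t^\gamma .
\]
\end{hypothesis}

\begin{definition}\label{DefNoise}
A filtration $\mathbb{G}=(\mathcal{G}_t)$ is called a \textbf{noise filtration} if, for every sequence $u_1>u_2>\cdots$ tending to $0$, there are independent random variables $\zeta_\infty,\zeta_1,\zeta_2,\dots$, with values in arbitrary measurable spaces, such that $\mathcal{G}_{u_i}=\sigma(\zeta_\infty,\zeta_j\,|\,j\ge i)$ up to null sets for all $i$.
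\end{definition}

The filtration of a cadlag process with independent increments is of this kind: take for $\zeta_\infty$ the initial value and for $\zeta_j$ the path of increments on $[u_{j+1},u_j]$. This includes countable families of independent Brownian motions and Poisson measures.

\begin{lemma}\label{LemDec}
Let $\phi$ be a function on a separable seminormed space, bounded by $K$ and $\gamma$-H\"older with constant $K$. Then $\phi=\sum_{n\ge0}f_n$, where $|f_n|\le2K2^{-n\gamma}$ and $f_n$ is Lipschitz with constant $2K2^{n(1-\gamma)}$. If $\beta$ verifies Hypothesis \ref{HypH}, the pieces of $\beta(t,\cdot)$ can be chosen to define drifts.
\end{lemma}
\begin{proof}
For $\theta\in]0,1]$, the function $\phi^\theta(x):=\inf_y\{\phi(y)+K\theta^{\gamma-1}\|x-y\|\}$ is bounded by $K$, is Lipschitz with constant $K\theta^{\gamma-1}$, and lies between $\phi-K\theta^\gamma$ and $\phi$. We take $f_0:=\phi^1$ and $f_n:=\phi^{2^{-n}}-\phi^{2^{-n+1}}$. For $\beta(t,\cdot)$ we use the seminorm $\|\cdot\|_t$. Measurability follows by restricting the infimum to a countable dense set.
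\end{proof}

\begin{remark}\label{RemCoins}
Let $G$ be uniform on $]-1,1[$ and $|b|,|b'|<1$. Then $\sgn(G+b)$ has mean $b$. The couplings of two random signs with means $b$ and $b'$ form a segment, whose endpoints are the laws of $(\sgn(G+b),\sgn(\pm G+b'))$.
\end{remark}

\section{A bounded drift which no noise can drive}\label{SNeg}

In this section $(s,\eta)=(0,0)$.

\begin{theorem}\label{ThNeg}
For every $\varepsilon>0$ there exists a drift $\beta$, continuous on $\R_+\times\Omega$, with the following properties.
\begin{enumerate}
\item $|\beta|\le\varepsilon$, and Hypothesis \ref{HypH} holds for every $\gamma<\frac13$.
\item The density of $\P^{0,0}$ with respect to Wiener measure lies in $[e^{-\varepsilon},e^{\varepsilon}]$.
\item Equation \eqref{SDE} has no solution in a noise filtration. In particular, $(\F^{0,0}_t)$ is not generated by a Brownian motion of any dimension.
\end{enumerate}
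\end{theorem}

The drift will depend on a label read from the signs of many past increments. We first choose the labelling so that two different beginnings cannot be steered to the same label.

\begin{lemma}\label{LemHash}
Let $N,n\ge1$. There is a map $h:\{-1,1\}^N\times\{-1,1\}^N\to\{1,\dots,2^{n^2}\}$ with the following property. Let $u\ne u'$ be in $\{-1,1\}^N$. Let $v,v'$ be sequences of $N$ random signs, adapted to a filtration $(\mathcal{H}_i)_{0\le i\le N}$, with $\E[v_i|\mathcal{H}_{i-1}]=\E[v'_i|\mathcal{H}_{i-1}]=0$. Then
\[
\P\big(h(u,v)=h(u',v')\,\big|\,\mathcal{H}_0\big)\le4/n^2 .
\]
\end{lemma}
\begin{proof}
Given $h,u,u'$, set $V_N(p,p'):=\one_{\{h(u,p)=h(u',p')\}}$. For words $p,p'$ of length $i<N$, set
\[
V_i(p,p'):=\max_{e=\pm1}\ \frac12\sum_{z=\pm1}V_{i+1}\big((p,z),(p',ez)\big).
\]
By Remark \ref{RemCoins}, $V_i$ evaluated along $(v,v')$ is a supermartingale. So the probability in the statement is at most $V_0$. Following the maximizing signs $e$, we see that $V_0$ is the proportion of words $p$ with $h(u,p)=h(u',\psi(p))$, for some bijection $\psi$ of the form $\psi(p)_i=e_i(p_1,\dots,p_{i-1})p_i$.

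With $M:=2^N$, there are $2^{M-1}$ such bijections. Choose the values of $h$ independently and uniformly. For fixed $u\ne u'$ and $\psi$, the number of coincidences is binomial with parameters $M$ and $2^{-n^2}$. It exceeds $4M/n^2$ with probability at most $2^M2^{-4M}$. Since $M^22^{M-1}2^{-3M}<1$, some $h$ works for all $u,u',\psi$.
\end{proof}

\begin{notation}
For $n\ge1$ we set $t_n:=2^{-n}$, $J_n:=[t_{n+1},t_n]$ and
\[
\varepsilon_n:=2^{-n^3},\qquad N_n:=4^{n^3+2n^2},\qquad\ell_n:=2^{-n-2}/N_n,\qquad\lambda_n:=4^{-n}N_n^{-3/2}.
\]
We cut $J_n$ into $2N_n$ \textbf{cells} of length $\ell_n$. The signs of the increments of $\omega$ over the first $N_n$ cells form a word $U_n(\omega)$, and those over the last $N_n$ cells a word $V_n(\omega)$; a zero increment counts as positive. With $h_n$ given by Lemma \ref{LemHash} for $(N_n,n)$, we set
\[
Z_n:=h_n(U_n,V_n),\qquad\chi_n:=1\wedge(m_n/\lambda_n),\qquad q_n:=2^{-n^2}Z_n\chi_n\in[0,1],
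\]
where $m_n(\omega)$ is the smallest absolute value of the $2N_n$ increments. Finally, $\varphi_n$ is the symmetric tent function of height $1$ supported by the first half of $J_n$.
\end{notation}

\begin{proof}[Proof of Theorem \ref{ThNeg}]
For a large integer $n_0$ we consider the drift
\[
\beta^0(t,\omega):=\sum_{n\ge n_0}\varepsilon_n\varphi_n(t)\,q_{n+1}(\omega).
\]

\textit{Step 1: regularity.} The function $\chi_n$ is $2/\lambda_n$-Lipschitz. If $\omega,\omega'$ give different signs on some cell of $J_n$, then $\chi_n(\omega)$ and $\chi_n(\omega')$ are both at most $2\|\omega-\omega'\|_{t_n}/\lambda_n$. So $q_n$ is also $2/\lambda_n$-Lipschitz, and for $t\in J_n$,
\[
|\beta^0(t,\omega)-\beta^0(t,\omega')|\le\varepsilon_n(2/\lambda_{n+1})^\gamma\|\omega-\omega'\|_t^\gamma .
\]
As $\log_2(1/\lambda_{n+1})=3n^3+O(n^2)$, Hypothesis \ref{HypH} holds for all $\gamma<\frac13$. Moreover $\beta^0$ is continuous and bounded by $\varepsilon_{n_0}$.

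\textit{Step 2: two copies.} Assume that $(X,W)$ solves \eqref{SDE} with drift $\beta^0$ in a noise filtration. We apply Definition \ref{DefNoise} to the endpoints $u_1>u_2>\cdots$ of the cells contained in $]0,t_{n_0}]$. Fix $m>n_0$. On a product space, let $\zeta'$ be obtained from $\zeta$ by replacing with independent copies those $\zeta_j$, $j<\infty$, for which $u_j\le t_m$. Each $X_{u_i}$ is a function of $\zeta$, and we let $X'_{u_i}$ be the same function of $\zeta'$. Primes will indicate quantities computed from $X'$. Since $Z_{n_0}(X)$ is a limit in probability of functions of finitely many coordinates of $\zeta$,
\begin{equation}\label{ECosy}
\P(Z_{n_0}=Z'_{n_0})\longrightarrow1\qquad\text{as }m\to\infty .
\end{equation}
We work in the filtration generated by both copies. In it, each of $\zeta_i,\zeta'_i$ is independent of the past at time $u_{i+1}$. So, given the joint past, the increment of $X$ over a cell $I\subset J_n$ is Gaussian with variance $\ell_n$ and mean $\varepsilon_nq_{n+1}\int_I\varphi_n$. The same holds for $X'$ with $q'_{n+1}$.

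\textit{Step 3: the labels stay different.} We have four bounds, in which $c>0$ is an absolute constant.
\begin{enumerate}
\item On a cell of $J_m$ the two signs are conditionally independent, so they differ with conditional probability at least $c$. Hence $\P(U_m=U'_m)\le(1-c)^{N_m}$.
\item The drift vanishes on the second half of $J_n$. By Lemma \ref{LemHash},
\[\P(U_n\ne U'_n,\ Z_n=Z'_n)\le4/n^2.\]
\item $\P(\chi_n<1)=\P(\chi'_n<1)\le2N_n\lambda_n/\sqrt{\ell_n}=4\cdot2^{-3n/2}$.
\item Suppose that $Z_{n+1}\ne Z'_{n+1}$ and $\chi_{n+1}=\chi'_{n+1}=1$. On each of the $N_n/2$ cells where $\varphi_n\ge\frac12$, the conditional probabilities of a positive increment for $X$ and for $X'$ differ by at least $c\varepsilon_n2^{-(n+1)^2}\sqrt{\ell_n}$. Whatever the coupling, the two signs differ with at least that conditional probability. So $U_n=U'_n$ has conditional probability at most
\[
\exp\Big(-\tfrac c2N_n\varepsilon_n2^{-(n+1)^2}\sqrt{\ell_n}\Big)=\exp\big(-c\,2^{n^2-5n/2-3}\big),
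\]
which is less than $e^{-n}$ for large $n$.
\end{enumerate}
Going down from $n=m$ to $n=n_0$, we obtain
\[
\P(Z_{n_0}=Z'_{n_0})\le(1-c)^{N_m}+\sum_{n\ge n_0}\big(4n^{-2}+8\cdot2^{-3n/2}+e^{-n}\big).
\]
For $n_0$ large this is at most $\frac12$ for all $m$, which contradicts \eqref{ECosy}. So $\beta^0$ verifies item 3 of the theorem.

\textit{Step 4: the density.} Let $\beta(t,\omega):=\beta^0(t,\omega)\,\big(1\wedge(2-\|\omega\|_t)^+\big)$. It is continuous and verifies item 1 for large $n_0$. A solution for $\beta$ solves the equation for $\beta^0$ up to the strictly positive time at which $|X|$ reaches $1$. Since on $J_n$ the drift $\beta^0$ depends only on the path over $J_{n+1}$, it can be continued from there, with the same $W$, into an adapted solution for $\beta^0$. So $\beta$ also verifies item 3.

Finally, $t\mapsto\beta(t,\omega)$ has total variation at most $3\sum_{n\ge n_0}\varepsilon_n$. It vanishes at $0$, after $t_{n_0}$, and as soon as $\|\omega\|_t\ge2$. Integration by parts gives $|\int\beta\,dX|\le6\sum_{n\ge n_0}\varepsilon_n$. Item 2 now follows from Girsanov's formula, for large $n_0$.
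\end{proof}

\section{Reflecting the excursions of a random walk}\label{SFlip}

We turn to the positive result. In this section and the next, $T\ge1$ is an integer and $\mathcal{C}$ is the space of continuous paths on $[0,T]$ starting at $0$, with the uniform norm $\|\cdot\|$.

\begin{notation}
Let $\delta$ be a negative power of $2$ and $h:=\delta^2$. A sequence of signs $(\xi_k)_{k\ge1}$ is identified with the \textbf{lattice path} $x$ given by $x(kh)=\delta(\xi_1+\dots+\xi_k)$ and linear interpolation. We denote by $S$ the lattice path with independent fair steps.

For $k\ge0$, let $\rho_k(x)\le\infty$ be the first $j>k$ with $x(jh)=x(kh)$. We denote by $R_kx$ the path obtained by changing the signs of the steps $k+1,\dots,\rho_k$. The map $R_k$ is an involution which preserves the first $k$ steps, the value of $\rho_k$ and the law of $S$.
\end{notation}

\begin{notation}
Let $\ell\in[2h,1]$ be a power of $2$ and $r:=\sqrt\ell$. Let $\mathcal{D}_\ell$ be the set of the $r^{-2}$ closed dyadic subintervals of $[0,1]$ of length $\ell$. We denote by $I_\ell$ the set of $k$ such that the smallest closed dyadic interval containing $[kh,\rho_k(S)h]$ belongs to $\mathcal{D}_\ell$.

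Let $J\in\mathcal{D}_\ell$ have midpoint $m$ and let $a\in\delta\mathbb{Z}\setminus\{0\}$. If $x$ visits the level $x(m)+a$ on both closed halves of $J$, we obtain $R_{J,a}x$ by reflecting the excursion of $x$ away from that level which straddles $m$. Otherwise $R_{J,a}x:=x$.
\end{notation}

The reflections $R_kS$, $k\in I_\ell$, are exactly the non-trivial ones among the $R_{J,a}S$. For a given $J$ there are at most $\osc_JS/\delta$ of them. Since $\|\osc_JS\|_{\mathcal{L}^p}\le C_pr$,
\begin{equation}\label{EMass}
\|\delta\,\#I_\ell\|_{\mathcal{L}^p}\le C_p/r .
\end{equation}
On the set where it is non-trivial, $R_{J,a}$ is injective, with inverse $R_{J,-a}$.

We need two lemmas, which are proved in the Appendix. For a function $g$ on $\mathcal{C}$ and $J\in\mathcal{D}_\ell$, we set $g_J(x):=\E[g(x^J+b_J)]$. Here $x^J$ is $x$ replaced by its chord on $J$, and $b_J$ is a Brownian bridge on $J$, equal to $0$ elsewhere. Clearly $g_J(R_{J,a}x)=g_J(x)$, and the Lipschitz constant of $g_J$ does not exceed that of $g$.

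\begin{lemma}\label{LemGauss}
Let $B$ be a Brownian motion and $g$ a bounded Lipschitz function on $\mathcal{C}$. Let $G$ be bounded and continuous, with $\limsup_{y\to x}\frac{|g(y)-g(x)|}{\|y-x\|}\le G(x)$ for all $x$. Then
\[
\sum_{J\in\mathcal{D}_\ell}\E\,|g(B)-g_J(B)|\le r\,\E[G(B)].
\]
\end{lemma}

\begin{lemma}\label{LemStab}
Assume $\delta\le r^3$ and let $J\in\mathcal{D}_\ell$. There is a function $\Gamma_J\ge\osc_J$ on lattice paths with the two following properties.
\begin{enumerate}
\item There is an absolute constant $C_0$ such that, for every $1$-Lipschitz function $f$ on $\mathcal{C}$ and all lattice paths $x,x'$,
\[
\delta\sum_a\Big(|f(R_{J,a}x)-f(x)|-|f(R_{J,a}x')-f(x')|\Big)^+\le C_0\big(\|x-x'\|+r^3\big)\Gamma_J(x).
\]
\item For all $\kappa\in]0,1[$ and $p\ge1$, $\ \P(\Gamma_J(S)>r^{1-\kappa})\le C_{p,\kappa}\,r^p$.
\end{enumerate}
\end{lemma}

Below, $o(1)$ stands for a quantity which tends to $0$ with $\delta$ when $\ell$ is fixed, \textit{uniformly} over the functions allowed by the statement.

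\begin{proposition}\label{PropLip}
Let $\kappa\in]0,1[$, $p\ge3$ and $r^3\le\theta\le1$. If $f$ is $1$-Lipschitz on $\mathcal{C}$ and $|f|\le\theta$, then
\[
\Big\|\delta\sum_{k\in I_\ell}|f(R_kS)-f(S)|\Big\|_{\mathcal{L}^p}\le C_{p,\kappa}\,r^{-1-\kappa}\sqrt{\theta r^3}+o(1).
\]
\end{proposition}
\begin{proof}
The idea is that the sum is itself almost a Lipschitz function of the path, so that Lemma \ref{LemGauss} can be applied with one of its powers as a weight. We set $\bar r:=r^{1-\kappa}$, $L:=C_0r^{-1-\kappa}$ and, for a lattice path $x$,
\[
F(x):=\delta\sum_{J\in\mathcal{D}_\ell}\ \sum_{|a|\le\bar r}|f(R_{J,a}x)-f(x)|\ \le\ 4r^{-1-\kappa}.
\]
For $y\in\mathcal{C}$ let $\tilde F(y):=4r^{-1-\kappa}\wedge\min_x\{F(x)+L\|y-x\|\}$. This function is $L$-Lipschitz, and $\tilde F(S)\le F(S)$.

On the event where $\Gamma_J(S)\le\bar r$ for all $J$, the sum in the statement equals $F(S)$, and $F(S)\le\tilde F(S)+Lr^3$ by item 1 of Lemma \ref{LemStab}. By item 2 and \eqref{EMass}, the complementary event contributes at most $Cr^2$ to the norm. Since $r^3\le\sqrt{\theta r^3}$, it remains to bound $\|\tilde F(S)\|_{\mathcal{L}^p}$.

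Let $v:=\tilde F^{p-1}$ and $R:=R_{J,a}$. We have
\[
|f(RS)-f(S)|\,v(S)\le|(fv)(RS)-(fv)(S)|+\theta\,|v(RS)-v(S)| .
\]
For any bounded $g$, the invariance of $g_J$ and the injectivity noted above give $\E|g(RS)-g(S)|\le2\,\E|g(S)-g_J(S)|$. Therefore
\[
\E[\tilde F^p(S)]\le\E[F(S)v(S)]\le4\bar r\sum_{J}\Big(\E\big[|fv-(fv)_J|(S)\big]+\theta\,\E\big[|v-v_J|(S)\big]\Big).
\]
The functions integrated in the first and last members are bounded and Lipschitz, with constants independent of $\delta$ and $f$. By Donsker's theorem in the bounded Lipschitz metric, we may replace $S$ by $B$ there at a cost $o(1)$. Lemma \ref{LemGauss} applies to $v$ with $G=pL\tilde F^{p-2}$, and to $fv$ with $G=\tilde F^{p-1}+\theta pL\tilde F^{p-2}$. So $z:=\|\tilde F(B)\|_{\mathcal{L}^p}$ verifies
\[
z^p\le C\bar rr\,\big(z^{p-1}+\theta Lz^{p-2}\big)+o(1).
\]
It follows that $z\le C(\bar rr+\sqrt{\bar rr\theta L})+o(1)\le Cr^{-1-\kappa}\sqrt{\theta r^3}+o(1)$. Finally, $\|\tilde F(S)\|_{\mathcal{L}^p}=z+o(1)$.
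\end{proof}

\begin{corollary}\label{CorHol}
Let $\gamma\in]\frac13,\frac12]$ and $c:=(3\gamma-1)/2$. Let $(\phi_t)_{t\in[0,T]}$ be functions on $\mathcal{C}$ with $|\phi_t|\le K$ and $|\phi_t(x)-\phi_{t'}(x')|\le K(|t-t'|+\|x-x'\|)^\gamma$. Then
\[
\Big\|\sup_{t\le T}\ \delta\sum_{k\in I_\ell}|\phi_t(R_kS)-\phi_t(S)|\Big\|_{\mathcal{L}^4}\le Cr^c+o(1),
\]
where $C$ depends only on $K,\gamma,T$.
\end{corollary}
\begin{proof}
We restrict $t$ to a grid of mesh $r^3$, and we keep in the decomposition of Lemma \ref{LemDec} only the pieces with $\theta:=2^{-n}\ge r^3$. This changes $\phi_t$ by at most $Cr^{3\gamma}$, hence changes the norm by at most $Cr^{3\gamma-1}$, by \eqref{EMass}. We apply Proposition \ref{PropLip} to each remaining piece divided by $2K\theta^{\gamma-1}$. Since $\gamma\le\frac12$, the corresponding $\mathcal{L}^p$ norm is at most
\[
C\theta^{\gamma-1}r^{-1-\kappa}\sqrt{\theta r^3}+o(1)\le Cr^{3\gamma-1-\kappa}+o(1).
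\]
There are $O(1+\log\frac1r)$ pieces, and the maximum over the grid costs a factor $Cr^{-3/p}$. We conclude by taking $\kappa$ small and $p$ large.
\end{proof}

\section{Random walks with a path-dependent bias}\label{SWalk}

In this section $\gamma\in]\frac13,\frac12]$, $c:=(3\gamma-1)/2$, and $\beta$ is a drift such that, on paths starting at $0$,
\begin{equation}\label{EJoint}
|\beta|\le K,\qquad|\beta(t,x)-\beta(t',x')|\le K\big(|t-t'|+\|x-x'\|_{t\vee t'}\big)^\gamma .
\end{equation}
Paths are extended by $0$ to negative times. For $\alpha\in]0,1]$ we set
\[
\beta^\alpha(t,x):=\beta(t,x^\alpha),\qquad x^\alpha(u):=\frac1\alpha\int_{u-\alpha}^ux(v)dv .
\]
The drift $\beta^\alpha$ verifies \eqref{EJoint} with the same $K$. In addition,
\begin{equation}\label{ESmooth}
|\beta^\alpha(t,x)-\beta^\alpha(t,x')|\le K\Big(\frac1\alpha\int_0^t|x-x'|(u)\,du\Big)^\gamma .
\end{equation}

\begin{notation}
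We assume $K\delta\le\frac12$ and set $N:=T/h$. A \textbf{word} $x\in\{-1,1\}^k$ is seen as a lattice path on $[0,kh]$, and $x+$, $x-$ are its two extensions. A function of words of length $k$ acts on longer paths through their first $k$ steps. For $|b|\le K$ we denote by $P(x,b)$ the probability giving mass $(1\pm\delta b)/2$ to $x\pm$. We set $b_k(x):=\beta^\alpha(kh,x)$.
\end{notation}

\begin{definition}
We define pseudometrics $d_k\le1$ on words of length $k$ by backward induction:
\[
d_N(x,y):=1\wedge\int_0^T|x-y|(u)\,du,\qquad d_k(x,y):=\mathcal{W}_{k+1}\big(P(x,b_k(x)),P(y,b_k(y))\big).
\]
Here $\mathcal{W}_{k+1}(P,Q)$ is the minimum of the integral of $d_{k+1}$ over the couplings of $P$ and $Q$. For $k<N$ we set
\[
w_k(x):=d_{k+1}(x+,x-),\qquad A_k:=\delta\sum_{j=k}^{N-1}w_j ,
\]
and $A_k:=0$ for $k\ge N$.
\end{definition}

The Kantorovich distance $\mathcal{W}_{k+1}$ verifies the triangle inequality, and
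\begin{equation}\label{ECost}
\mathcal{W}_{k+1}\big(P(x,b),P(x,b')\big)\le\tfrac\delta2\,|b-b'|\,w_k(x).
\end{equation}
So $A_0$ measures the total cost of perturbing the bias. The trivial bound is $A_0\le T/\delta$. The next result says that, in fact, $A_0$ stays of order one.

\begin{proposition}\label{PropA}
There is a constant $C$, depending on $K,\gamma,T$ but not on $\alpha$, such that $\limsup_{\delta\to0}\|A_0(S)\|_{\mathcal{L}^4}\le C$.
\end{proposition}
\begin{proof}
For a word $x$, we write $\E_x$ for the expectation given that $S$ begins with $x$. Let $M_k<\infty$ be the maximum of $\E_x[A_j(S)]$ over $j\ge k$ and words $x$ of length $j$. Expanding the power and conditioning successively gives Khasminskii's inequality
\begin{equation}\label{EKhas}
\E_x[A_k(S)^p]\le p!\,M_k^p\qquad\text{for $x$ of length $k$ and }p=1,2,\dots
\end{equation}
It is therefore enough to bound $M_0$. We fix a small power of two $T_0\le1$, to be chosen later, and set $n_0:=T_0/h$. We also fix $k_0<N$ and a word $x_0$ of length $k_0$. In Steps 1 and 2, norms are taken under $\E_{x_0}$, and all bounds are uniform in $(k_0,x_0)$.

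\textit{Step 1: a linear inequality for $w$.} Let $k_0\le k<N$ and let $x$ be a word of length $k$ extending $x_0$. Let $Y$ be the walk which begins with $x+$ and has transitions $P(\cdot,b_j(\cdot))$ up to step $N$, and fair steps afterwards. Then $Z:=R_kY$ begins with $x-$ and is adapted to $Y$. Given the first $j>k$ steps, its transition is $P(Z,-b_j(Y))$ if $j<\rho_k$, and $P(Z,b_j(Y))$ otherwise. For $j<N$ we set
\[
D_{k,j}(y):=|b_j(R_ky)-b_j(y)|+2K\one_{\{k<j<\rho_k(y)\}},
\]
and $D_{k,N}(y):=d_N(R_ky,y)$. By the triangle inequality and \eqref{ECost},
\[
d_j(Y,Z)\le\E\big[d_{j+1}(Y,Z)\,\big|\,\text{first $j$ steps}\big]+\tfrac\delta2D_{k,j}(Z)\,w_j(Z).
\]
We sum these inequalities over $k<j<N$. The density of $Y$ with respect to the law of $S$ under $\E_x$ is at most $2\Lambda$, where, for a path $y$ with steps $\xi_j$,
\[
\Lambda(y):=\max_{k_0\le i<N}\ \prod_{i<j<N}\big(1+\delta b_j(y)\xi_{j+1}\big).
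\]
Since $R_k$ is an involution preserving the latter law, we get
\begin{equation}\label{ELin}
w_k(x)\le\E_x\Big[\Lambda(R_kS)\Big(2D_{k,N}(S)+\delta\sum_{k<j<N}D_{k,j}(S)\,w_j(S)\Big)\Big].
\end{equation}
All moments of $\Lambda(S)$ are bounded in terms of $K$ and $T$. Indeed, the partial products starting from $k_0$ and their inverses are submartingales, the $q$-th power of a factor has conditional mean at most $1+C_q\delta^2$ for every real $q$, and Doob's inequality applies.

Let $I:=\{k: k_0\le k<(k_0+n_0)\wedge N\}$. Summing \eqref{ELin} over $k\in I$ yields
\begin{equation}\label{EWindow}
\E_{x_0}\Big[\delta\sum_{k\in I}w_k(S)\Big]\le\E_{x_0}\big[\Xi\,(2+A_{k_0}(S))\big],\qquad\Xi:=\max_{j\le N}\ \delta\sum_{k\in I}\Lambda(R_kS)D_{k,j}(S).
\end{equation}

\textit{Step 2: $\Xi$ is small.} We use the notation of Section \ref{SFlip} for the increments of $S$ after time $k_0h$, with indices shifted by $k_0$. The set $I$ is covered by the sets $I_\ell$, $2h\le\ell\le T_0$, together with
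\[
I_*:=\{k\in I:\rho_k(S)>k_0+n_0\}.
\]
Let $\Xi_\ell$ be defined like $\Xi$ with the sum restricted to $I\cap I_\ell$. Let $\Theta_\ell$ be the same quantity without the factors $\Lambda(R_kS)$. We define $\Xi_*$ and $\Theta_*$ likewise. We claim that
\begin{equation}\label{ETheta}
\|\Theta_\ell\|_{\mathcal{L}^4}\le Cr^c+o(1)\qquad\text{and}\qquad\|\Theta_\ell\|_{\mathcal{L}^4}\le C\alpha^{-\gamma}r^c .
\end{equation}

The case $j=N$ contributes at most $2\ell\sum_J(\osc_JS)^2$, whose norm is at most $Cr^2$. For $j<N$, the indicator in $D_{k,j}$ selects excursions lying in a single $J$. It contributes at most $2K\max_J\osc_JS$, whose norm is at most $C(r^{-2}r^4)^{1/4}=Cr^{1/2}$.

There remain the terms $|b_j(R_kS)-b_j(S)|$. For the first bound in \eqref{ETheta}, we apply Corollary \ref{CorHol}, with $\phi_t(y)$ the value of $\beta^\alpha(t,\cdot)$ at the concatenation of $x_0$ and $y$. For the second, \eqref{ESmooth} bounds their contribution by
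\[
K\sum_J\osc_JS\,\big(2\ell\osc_JS/\alpha\big)^\gamma,
\]
whose norm is at most $C\alpha^{-\gamma}r^{3\gamma-1}$. This proves \eqref{ETheta}.

We now restore the factors $\Lambda$. Let $q\ge4$. Since $D_{k,j}\le4K$, H\"older's inequality gives
\[
\Xi_\ell\le C\Big(\delta\sum_{k\in I_\ell}\Lambda(R_kS)^q\Big)^{1/q}\Theta_\ell^{1-1/q}.
\]
The event $\{k\in I_\ell\}$ is invariant under $R_k$. So the sum in parentheses has expectation $\E_{x_0}[\delta\#I_\ell\,\Lambda(S)^q]$, which is at most $C/r$ by \eqref{EMass}. Thus
\[
\|\Xi_\ell\|_{\mathcal{L}^2}\le Cr^{-1/q}\|\Theta_\ell\|_{\mathcal{L}^4}^{1-1/q}.
\]
We fix $q$ so large that $c':=c(1-1/q)-1/q>0$.

For $k\in I_*$, the values $S(kh)$ differ from one another and from $S(k_0h+T_0)$. So $\delta\#I_*$ is at most the oscillation of $S$ on an interval of length $T_0$, and the same argument gives $\|\Xi_*\|_{\mathcal{L}^2}\le CT_0^{1/4}$.

We sum over $\ell$ using the first bound in \eqref{ETheta}. The second bound provides a summable majorant which does not depend on $\delta$, so we may pass to the limit term by term:
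\[
\limsup_{\delta\to0}\ \max_{k_0,x_0}\|\Xi\|_{\mathcal{L}^2}\le CT_0^{c'/2}+CT_0^{1/4},
\]
with $C$ independent of $\alpha$ and $T_0$. We choose $T_0$ such that the right-hand side is less than $\frac14$.

\textit{Step 3: conclusion.} For small $\delta$, \eqref{EWindow} and \eqref{EKhas} give
\[
\E_{x_0}[A_{k_0}(S)]\le\tfrac12+\tfrac12M_{k_0}+M_{k_0+n_0}.
\]
Taking the maximum over $k_0\ge k$ and $x_0$, we find $M_k\le1+2M_{k+n_0}$. Hence $M_0\le2^{T/T_0}$.
\end{proof}

\section{Construction of a generating Brownian motion}\label{SPos}

\begin{theorem}\label{ThPos}
Assume that $\beta$ verifies Hypothesis \ref{HypH} for some $\gamma>\frac13$, and let $(s,\eta)\in\R_+\times\Omega$. Under $\P^{s,\eta}$, let $W$ be the Brownian motion defined by \eqref{SDE} from the canonical process. Let $\mathcal{S}$ be the set of predictable sign-valued processes on $[s,+\infty[$, equipped with the complete metric of $L^2(e^{-t}dt\otimes d\P^{s,\eta})$.

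Then, for all $H$ in a dense $G_\delta$ subset of $\mathcal{S}$, the Brownian motion $B^H:=\int_s^\cdot H_udW_u$ generates $(\F^{s,\eta}_t)_{t\ge s}$.
\end{theorem}

After a shift in time and space we may assume $(s,\eta)=(0,0)$, and we write $\P$ and $(\F_t)$. Since $\beta$ is bounded, we may also assume $\gamma\le\frac12$. A change of variables then provides regularity in time.

\begin{lemma}\label{LemTime}
It is enough to prove Theorem \ref{ThPos} when $\beta$ verifies \eqref{EJoint}.
\end{lemma}
\begin{proof}
We write $\beta=\sum f_n$ as in Lemma \ref{LemDec}, with $f_n(t,\cdot):=0$ for $t<0$. Let $a>0$ and $a_n:=a2^{-n}$. Let $\bar f_n(t,x)$ be the average of $f_n(\cdot,x)$ over $[t-a_n,t]$. It is bounded by $C2^{-n\gamma}$, and it is Lipschitz in $(t,x)$ with constant $C_a2^{n(1-\gamma)}$. So $\bar\beta:=\sum\bar f_n$ verifies \eqref{EJoint} with some constant. The map $\Psi$ defined by
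\[
\Psi(x)(t):=\int_0^t(\beta-\bar\beta)(u,x)du=\sum_n\int_{t-a_n}^tf_n(u,x)\Big(1-\frac{t-u}{a_n}\Big)du
\]
is $\frac12$-Lipschitz for every seminorm $\|\cdot\|_t$, if $a$ is small. Hence $\mathrm{Id}-\Psi$ has a non-anticipative $2$-Lipschitz inverse. The process $X-\Psi(X)$ therefore has the same filtration as $X$. It solves \eqref{SDE} with the same $W$ and with the drift $\bar\beta(t,(\mathrm{Id}-\Psi)^{-1}x)$, which verifies \eqref{EJoint}.
\end{proof}

From now on we assume \eqref{EJoint}.

\begin{proposition}\label{PropApprox}
For every integer $T\ge1$ there is a sequence $Q^m\to1$ in $\mathcal{S}$ such that $\E[X_t\,|\,\sigma(B^{Q^m})]\to X_t$ in $\mathcal{L}^2$ for all $t\le T$.
\end{proposition}
\begin{proof}
\textit{Step 1: an embedded walk.} Let $\tau_0:=0$ and let $\tau_{k+1}$ be the first time after $\tau_k$ at which $|W-W_{\tau_k}|=\delta$. Then $\max_{k\le N}|\tau_k-kh|\to0$ in probability as $\delta\to0$. Denoting by $F_\delta$ the distribution function of $\tau_1$, we set
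\[
G_{k+1}:=\sgn(W_{\tau_{k+1}}-W_{\tau_k})\,F_\delta(\tau_{k+1}-\tau_k).
\]
By symmetry and the strong Markov property, $G_{k+1}$ is uniform on $]-1,1[$ and independent of $\F_{\tau_k}$.

Let $c_k$ be $\F_{\tau_k}$-measurable and bounded by $K$, and let $Y$ be the lattice path with steps $\sgn(G_{k+1}+\delta c_k)$. Such a step differs from $\sgn G_{k+1}$ with probability at most $K\delta/2$. So $Y(kh)-W_{\tau_k}-h\sum_{j<k}c_j$ is a martingale whose increments have variance at most $2K\delta^3$, and
\begin{equation}\label{ETrack}
\E\Big[\max_{k\le N}\Big|Y(kh)-W_{\tau_k}-h\sum_{j<k}c_j\Big|^2\Big]\le8KT\delta .
\end{equation}
We choose $c_k:=\beta(\tau_k,X)$. By \eqref{ETrack} and \eqref{EJoint}, $\|Y-X\|_T\to0$ in probability as $\delta\to0$.

\textit{Step 2: a second walk.} We fix $\alpha$ and use the notation of Section \ref{SWalk}. We construct recursively $\F_{\tau_k}$-measurable signs $Q_k$ and a lattice path $Y'$ with steps
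\[
\sgn\big(Q_kG_{k+1}+\delta b_k(Y')\big).
\]
Given $\F_{\tau_k}$, the two possible values of $Q_k$ produce the two extreme couplings of $P(Y,c_k)$ and $P(Y',b_k(Y'))$, by Remark \ref{RemCoins}. One of them is optimal for $d_{k+1}$; we select it, taking $Q_k=1$ in case of a tie. By the triangle inequality and \eqref{ECost},
\[
\E[d_{k+1}(Y,Y')\,|\,\F_{\tau_k}]\le d_k(Y,Y')+\tfrac\delta2|c_k-b_k(Y)|\,w_k(Y).
\]
With $e:=\max_{k<N}|c_k-b_k(Y)|$, it follows that
\[
\E[d_N(Y,Y')]\le\|e\|_{\mathcal{L}^2}\,\|A_0(Y)\|_{\mathcal{L}^2}.
\]
In its own filtration, $Y$ has steps whose conditional means are bounded by $K\delta$. So the density of its first $N$ steps with respect to those of $S$ has second moment at most $e^{K^2T}$. By Proposition \ref{PropA} and the Cauchy--Schwarz inequality,
\[
\limsup_{\delta\to0}\E[d_N(Y,Y')]\le C\,\big\|\,\|X-X^\alpha\|_T^\gamma\big\|_{\mathcal{L}^2}.
\]
Here $C$ does not depend on $\alpha$, so the right-hand side tends to $0$ with $\alpha$. We choose a sequence $(\alpha_m,\delta_m)\to(0,0)$ along which $\E[d_N(Y,Y')]\to0$.

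\textit{Step 3: the new Brownian motion.} Let $Q^m$ equal $Q_k$ on $]\tau_k,\tau_{k+1}]$ for $k<N$, and $1$ elsewhere. Set $W':=B^{Q^m}$. The construction of Step 1, applied to $W'$, gives the same times $\tau_k$ and the variables $Q_kG_{k+1}$. Thus $Y'$ is $\sigma(W')$-measurable, and \eqref{ETrack} holds for $Y'$, $W'$ and $b_k(Y')$.

In particular, $Y'$ is asymptotically the sum of a Brownian motion and a $K$-Lipschitz process, so its laws are tight in $\mathcal{C}$. Together with $d_N(Y,Y')\to0$, this gives $\|Y'-X\|_T\to0$ in probability. So the square integrable variable $X_t$ is a limit in probability of $\sigma(W')$-measurable variables. By truncation, it is the $\mathcal{L}^2$ limit of its conditional expectations.

Finally, \eqref{ETrack} for $Y'$ shows that $W'_T\to X_T-\int_0^T\beta(t,X)dt=W_T$ in probability, hence in $\mathcal{L}^2$. By It\^o's isometry, $\E\int_0^T|Q^m_t-1|^2dt\to0$. Since $\tau_N\to T$, we have $Q^m\to1$ in $\mathcal{S}$.
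\end{proof}

\begin{proof}[Proof of Theorem \ref{ThPos}]
For $t,\varepsilon>0$, let $O_{t,\varepsilon}$ be the set of $H\in\mathcal{S}$ such that
\[
\|X_t-\E[X_t\,|\,\sigma(B^H)]\|_{\mathcal{L}^2}<\varepsilon .
\]
The left-hand side is the infimum of $\|X_t-\psi(B^H)\|_{\mathcal{L}^2}$ over bounded continuous $\psi$ on $\Omega$. So $O_{t,\varepsilon}$ is open. We show that it is dense.

Consider processes $H$ of the following form: for some $0=s_0<\dots<s_p=T$, with $T\ge t$ an integer,
\[
H=g_i(X_{s_1},\dots,X_{s_i})\ \text{ on }]s_i,s_{i+1}],\qquad H=1\ \text{ after }T,
\]
where the $g_i$ are sign-valued Borel functions, continuous Lebesgue almost everywhere. Such processes are dense in $\mathcal{S}$, because finite unions of rectangles generate the predictable $\sigma$-field up to null sets.

We fix such an $H$ and take $Q^m$ from Proposition \ref{PropApprox}. Let $W^m:=B^{Q^m}$ and $X^m_u:=\E[X_u|\sigma(W^m)]$. The increments of $W^m$ after time $u$ are independent of $\F_u$, so $X^m_u$ is a function of the restriction of $W^m$ to $[0,u]$. We define $H^m\in\mathcal{S}$ by
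\[
H^m:=g_i(X^m_{s_1},\dots,X^m_{s_i})\,Q^m\ \text{ on }]s_i,s_{i+1}],\qquad H^m:=Q^m\ \text{ after }T.
\]
The vector $(X_{s_1},\dots,X_{s_p})$ has a density, so $H^m\to H$ in $\mathcal{S}$. By induction on $i$, $W^m$ can be recovered from $B^{H^m}$. Therefore $H^m\in O_{t,\varepsilon}$ for large $m$, and $O_{t,\varepsilon}$ is dense.

By Baire's theorem, the intersection of the $O_{t,\varepsilon}$ over positive rationals $t,\varepsilon$ is a dense $G_\delta$ set. For $H$ in this set, $X$ is $\sigma(B^H)$-measurable up to null sets. If $E\in\F_t$, then, since $B^H$ is an $(\F_t)$-Brownian motion,
\[
\one_E=\P(E\,|\,\sigma(B^H))=\P(E\,|\,\sigma(B^H_u,u\le t))\quad\text{a.s.}
\]
So $B^H$ generates $(\F_t)$.
\end{proof}

We end by checking that $H=1$ does not suffice in general. The example is a H\"older continuous version of the one in \cite{Ts75}.

\begin{example}\label{ExTs}
\upshape
For $n\ge2$ let $t_n:=2^{-n}$ and $a_n:=2^{-n^2-n-1}$. Let $g_n:\R\to[0,1]$ be $n^2$-Lipschitz, equal to $0$ on $[n^{-2},1-n^{-2}]$, and such that $g_n(y+1)=1-g_n(y)$. We set
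\[
y_n(\omega):=\frac{\omega(t_n)-\omega(t_{n+1})}{a_n},\qquad p_n:=g_n(y_n).
\]
Let $\beta(t,\cdot):=2^{-n^2}p_{n+1}$ for $t\in]t_{n+1},t_n]$, $n\ge2$, and $\beta:=0$ elsewhere. This drift verifies Hypothesis \ref{HypH} for every $\gamma<1$.

Let $(X,W)$ be a solution starting from $(0,0)$. Then $y_n(X)=y_n(W)+p_{n+1}(X)$. Call $n$ good if $y_n(X)$ is at distance at least $n^{-2}$ from $\mathbb{Z}$; in that case $p_n(X)\in\{0,1\}$. An index fails to be good with probability $O(n^{-2})$, so almost surely all large $n$ are good.

Define $\tilde X$ with the same $W$, using on $]t_{n+1},t_n]$ the drift $2^{-n^2}(1-p_{n+1}(X))$ as long as all indices larger than $n$ are good, and following \eqref{SDE} afterwards. This process is adapted. If all indices from $n$ on are good, then $y_n(\tilde X)=y_n(X)\pm1$, so $p_n(\tilde X)=1-p_n(X)$. Hence $(\tilde X,W)$ is also a solution, and $\tilde X\ne X$. The pairs $(X,W)$ and $(\tilde X,W)$ have the same law, so $X$ is not a function of $W$. By Theorem \ref{ThPos}, its filtration is nevertheless Brownian.
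\end{example}

\appendix
\section{Proofs of the lemmas of Section \ref{SFlip}}

\begin{proof}[Proof of Lemma \ref{LemGauss}]
Let $\pi$ be the linear interpolation on a dyadic grid $(u_i)$ of mesh smaller than $\ell$. By dominated convergence as the mesh tends to $0$, it is enough to treat $g\circ\pi$ and $G\circ\pi$. So we may regard $g$ as a Lipschitz function of the non-degenerate Gaussian vector $(B_{u_i})_{u_i>0}$. It is differentiable almost everywhere, with $\sum_i|\partial_ig|\le G$.

We use the rotation argument of Maurey and Pisier \cite{Pi}. Write $B=B^J+b$, where the bridge $b$ is independent of $B^J$, and let $b'$ be an independent copy of $b$. For every $\vartheta$, the pair
\[
\big(B^J+b\cos\vartheta+b'\sin\vartheta,\ -b\sin\vartheta+b'\cos\vartheta\big)
\]
has the law of $(B,b')$. Integrating the derivative over $\vartheta\in[0,\frac\pi2]$, we get
\[
\E|g(B)-g_J(B)|\le\E|g(B^J+b)-g(B^J+b')|\le\frac\pi2\,\E\Big|\sum_i\partial_ig(B)\,b'(u_i)\Big|.
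\]
Now $b'$ is independent of $B$, vanishes outside the interior of $J$, and verifies $\E|b'(u_i)|\le r/2$. The interiors of the intervals $J$ are disjoint, so summing over $J$ gives the result.
\end{proof}

\begin{proof}[Proof of Lemma \ref{LemStab}]
Let $m$ be the midpoint of $J$ and $\hat x:=x-x(m)$. For $u\in J$, let $\mu(u)$ be the minimum of $\hat x$ between $m$ and $u$. If $\hat x(u)>\mu(u)$, then $\mu(u)\in\delta\mathbb{Z}$. For $z\in\delta\mathbb{Z}$, let $Q(z)$ be the supremum of $(\hat x-\mu)(u)$ over those $u\in J$ with $\mu(u)=z$, and $Q(z):=0$ if there are none. We set
\[
\Sigma(x):=\sum_zQ(z)\one_{\{Q(z)>r^3\}},\qquad\Gamma_J(x):=\osc_Jx+\Sigma(x)+\Sigma(-x).
\]

\textit{Item 1.} By symmetry we consider only $a<0$. Let $e:=2\|x-x'\|$, so that $\|\hat x-\hat x'\|\le e$. Let $-d$ be the lowest level which $\hat x$ visits on both halves of $J$. The terms with $a<-d$ vanish. There are at most $e/\delta+1$ terms with $-d\le a<-d+e$, and each is at most $2\osc_Jx$.

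For the remaining values of $a$, at most $\osc_Jx/\delta$ in number, both reflections are non-trivial. Let $E,E'\subset J$ be the two excursion intervals. Then
\[
R_{J,a}x-x=2(a-\hat x)\one_E,\qquad R_{J,a}x'-x'=2(a-\hat x')\one_{E'}.
\]
If $u$ belongs to exactly one of $E,E'$, then between $m$ and $u$ one of $\hat x,\hat x'$ has reached $a$ and the other has not gone below $a$. So $|\mu(u)-a|\le e$, and both $|\hat x(u)-a|$ and $|\hat x'(u)-a|$ are at most $2e+(\hat x-\mu)(u)$. Consequently
\[
\|R_{J,a}x-R_{J,a}x'\|\le5e+2r^3+2\sum_{|z-a|\le e}Q(z)\one_{\{Q(z)>r^3\}}.
\]
The term of index $a$ in the statement is at most $\|R_{J,a}x-R_{J,a}x'\|+\|x-x'\|$. Each $z$ is within distance $e$ of at most $2e/\delta+1$ values of $a$. Summing over $a$ and using $\delta\le r^3$ proves item 1.

\textit{Item 2.} For $y>0$, let $n(y)$ be the number of excursions of $\hat S-\mu$ away from $0$, on the right half of $J$, which reach the height $y$. Consider the martingale transform $M$ of $S$ whose integrand equals $1$ from each grid time at which such an excursion first reaches height at least $y$ until the end of that excursion, and equals $0$ otherwise. During these periods $\mu$ is constant. Each completed period contributes at most $-y$ to $M$, and an uncompleted one at most $\osc_JS$. Moreover $y\le\osc_JS$ if $n(y)\ge1$. Writing $M$ also for the final value of the transform, we obtain
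\[
y\,n(y)\le|M|+2\osc_JS .
\]
By Burkholder's inequality, $\|y\,n(y)\|_{\mathcal{L}^q}\le C_qr$ for every $q$. The left half of $J$ is treated in the same way after reversing time.

On $\{\osc_JS\le1\}$, the variable $\Sigma(S)$ is at most the sum of $2y\,n(y)$ over both halves and over the $O(1+\log\frac1r)$ values $y=2^ir^3\le1$, $i\ge0$. The same applies to $\Sigma(-S)$. Hence
\[
\big\|\Gamma_J(S)\one_{\{\osc_JS\le1\}}\big\|_{\mathcal{L}^q}\le C_q\,r\Big(1+\log\frac1r\Big),\qquad\P(\osc_JS>1)\le C_qr^q .
\]
Item 2 follows from Markov's inequality with $q$ large.
\end{proof}

\end{document}
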